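# Isolating the roots of an integer polynomial in almost linear time, with an application to curve topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We isolate all complex roots of a square-free integer polynomial of degree $n$ and bit size $\tau$ deterministically in $\tilde O(n^{1+\varepsilon}\tau)$ bit operations, for every fixed $\varepsilon>0$. This is almost linear in the input size. The best previous bound was Pan's $\tilde O(n^2\tau)$. As a consequence, the topology of a real plane curve of degree $d$, and isolating boxes for a bivariate system, can be computed by Monte Carlo algorithms in $\tilde O(d^{4+\varepsilon}+d^{3+\varepsilon}\tau)$ bit operations. The previous bound for both problems was $\tilde O(d^6+d^5\tau)$.

## 1. Introduction

### Previous results

The best known worst-case bound for isolating the roots of a square-free integer polynomial is $\tilde O(n^2\tau)$. It follows from Pan's approximate factorization theorem [Pa], which builds on Schönhage's work [Sc]. The adaptive algorithms of [MSW, BSSY] take $\tilde O(n^3+n^2\tau)$. Moroz [Mo] obtains $\tilde O(n(\tau+\log\kappa))$ for condition number $\kappa$, which is again $\tilde O(n^2\tau)$ in the worst case.

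Feng and Nir [FN] recently found the *integer* roots in $\tilde O(n\tau)$ using Pan's theorem. They report that they could not verify parts of its running-time analysis. We do not use that theorem.

For the topology of a plane curve the record is $\tilde O(d^6+d^5\tau)$. It was obtained with randomization in [MSW], deterministically in [KoS], and without changing coordinates by Diatta, Diatta, Rouillier, Roy and Sagraloff [DDRRS]. The same bound is the record for isolating the solutions of a bivariate system [KoS, BLM]. It is the cost of isolating the roots of one resultant. A *symbolic* solution of the system can be computed faster [MS].

### New results

Fix any $\varepsilon>0$.

**Theorem A.** Let $f\in\mathbb Z[x]$ be square-free, of degree $n$, with coefficients of at most $\tau$ bits.

1. A deterministic algorithm computes $n$ disjoint discs, each containing one root of $f$, and decides which roots are real, in $\tilde O(n^{1+\varepsilon}\tau)$ bit operations.
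2. Let an integer $L_\zeta\ge0$ be given for each root $\zeta$, and let $g\in\mathbb Z[x]$ have degree at most $n$ and $\tau$-bit coefficients. Then every $\zeta$ and every $g(\zeta)/f'(\zeta)$ can be computed within $2^{-L_\zeta}$ in $\tilde O(n^\varepsilon(n\tau+\sum_\zeta L_\zeta))$ bit operations in total.

For arbitrary $f$, taking the square-free part first [GG] gives a Las Vegas bound of $\tilde O(n^{2+\varepsilon}+n^{1+\varepsilon}\tau)$.

**Theorem B.** Let $P\in\mathbb Z[X,Y]$ be square-free, of total degree $d$, with $\tau$-bit coefficients. A straight-line planar graph isotopic to the real curve $P=0$ can be computed

- by a Monte Carlo algorithm in $\tilde O(d^{4+\varepsilon}+d^{3+\varepsilon}\tau)$ bit operations;
- by a Las Vegas algorithm in $\tilde O(d^5+d^4\tau)$ expected bit operations.

**Theorem C.** For two coprime polynomials in $\mathbb Z[X,Y]$ of degree at most $d$ with $\tau$-bit coefficients, a Monte Carlo algorithm computes disjoint isolating boxes for all common complex zeros in $\tilde O(d^{4+\varepsilon}+d^{3+\varepsilon}\tau)$ bit operations.

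Theorems B and C allow arbitrary singularities. Unlike [DDRRS], they use randomness and a shear.

### Method

The algorithm for Theorem A is Weyl's quadtree subdivision [We] with the usual Taylor exclusion test (see [SY]). Three facts make it almost linear.

1. A polynomial with short coefficients can be evaluated at long arguments in time roughly its size *plus* the total precision (§2). We adapt the method of Kedlaya and Umans [KU]. In earlier numerical evaluation bounds [Mo, GHHKS], the precision multiplies the number of coefficients.
2. Subdividing a square $S$ needs only about $k(S)^2$ bits of local information, where $k(S)$ measures the drop of $\log|f|$ from the parent square. The sum of all $k(S)^2$ is $\tilde O(n\tau)$ (§3). This estimate is in the spirit of continuous amortization [BKY].
3. This information can be supplied at almost no extra cost by a hierarchy of local Taylor models, refreshed as the level sets of $|f|$ are swept (§4). The use of several precision levels is analogous to the half-gcd algorithm.

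Section 5 combines these with an adaptive version of Moroz's covering of the disc [Mo]. Section 6 uses the multiplicity-weighted amortization of [DDRRS].

### Conventions

We count bit operations on a logarithmic-cost RAM. The notation $\tilde O$ hides powers of logarithms, with constants and exponents depending on $\varepsilon$. We use standard fast arithmetic [GG]. Logarithms are to base 2, and $\log^+=\max(0,\log)$. The closed disc with center $c$ and radius $r$ is $D(c,r)$.

We write $\|f\|$ for the sum of the moduli of the coefficients; this norm is submultiplicative. The Mahler measure $M(f)=|\mathrm{lc}\,f|\prod_\zeta\max(1,|\zeta|)$ satisfies $M(f)\le\|f\|$.

**Lemma 1.1.** Suppose $g'(c)\neq0$, $|g'(z)-g'(c)|\le|g'(c)|/2$ on $D(c,r)$, and $2|g(c)/g'(c)|\le r$. Then $g$ has exactly one zero in $D(c,r)$. It is simple and lies within $2|g(c)/g'(c)|$ of $c$.

*Proof.* The map $z\mapsto z-g(z)/g'(c)$ is a $\frac12$-contraction of the disc into itself. ∎

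## 2. Evaluation at long arguments

Let $f$ have total degree at most $n$, with $\|f\|\le2^\tau$ and $\tau\ge\log 2n$. A *query* $(z,L)$ asks for $f(z)$ within $2^{-L}$. Its *price* is
$$L+\tau+n\log^+|z|,$$
where $|z|$ is the maximum norm. The point $z$ need only be supplied to $O(\text{price})$ bits.

**Proposition 2.1.** If $f$ has integer coefficients and $r\in\{1,2\}$ variables, a batch of queries of total price $\Pi$ can be answered in $\tilde O(n^\varepsilon(n^r\tau+\Pi))$ bit operations.

*Proof.* First let $F$ be an integer polynomial in a constant number $m$ of variables, of total degree at most $D$, with $\|F\|\le2^\tau$.

*Step 1 (following [KU]): $N$ values modulo a prime $p$.* Lift the coefficients and the points to $[0,p)$. The resulting integer values have $O(D\log p)$ bits, so they are determined by their residues modulo the primes $\ell=O(D\log p)$. For each such $\ell$, tabulate the polynomial on all of $\mathbb F_\ell^m$, one variable at a time. Look up the $N$ values and apply Chinese remaindering. Up to powers of logarithms, including $\log p$, the cost is $D^{m+2}+DN$.

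*Step 2: exact values at integer points.* Suppose the coordinates of a point $a$ have at most $b_a\ge\tau$ bits, and put $\Sigma=\sum_ab_a$. Write each coordinate as $a_j=A_j(2^\tau)$, where $A_j\in\mathbb Z[T]$ has degree at most $b_a/\tau$ and $\tau$-bit coefficients. Then $F(A_1,\dots,A_m)$ has degree at most $Db_a/\tau$ and coefficients of $\tilde O(D\tau)$ bits.

Compute these univariate polynomials modulo the first $\tilde O(D\tau)$ primes exceeding $D\Sigma/\tau$, by evaluation and interpolation. For each prime this needs one call to Step 1, on $O(D\Sigma/\tau)$ points in total. Chinese remaindering and the substitution $T=2^\tau$ give all $F(a)$ in time $\tilde O(D^{m+3}\tau+D^3\Sigma)$.

For a Gaussian integer point $a+ia'$, interpolate $F(a+Ua')$ from $U=0,\dots,D$ and put $U=i$. The cost becomes
$$\tilde O(D^{m+3}\tau+D^4\Sigma).\tag{2.1}$$

*Step 3: reduction to small degree.* Fix an integer $h\ge4/\varepsilon$ and put $\Delta=\lceil(n+1)^{1/h}\rceil$. Writing exponents in base $\Delta$ expresses $f$ as a polynomial $F_0$ in the $rh$ quantities $x_i^{\Delta^j}$, $0\le j<h$. It has the same coefficients as $f$ and total degree at most $D=rh\Delta$. Let $F$ be its homogenization, so that $m=rh+1$.

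For a query $(z,L)$, approximate each $z_i^{\Delta^j}$ within $2^{-b}$ by a Gaussian integer divided by $2^{b+1}$. This changes the value of $F_0$ by at most
$$2^\tau\max(1,|z|)^n\big((1+2^{-b})^D-1\big).$$
Hence $b=O(\text{price})$ suffices. One exact value of $F$, at a point with $O(\text{price})$ bits, then answers the query. Since $D^{m+3}=O(n^{r+4/h})$ and $D^4=O(n^{4/h})$, the result follows from (2.1). ∎

## 3. The Weyl tree

In §§3–4, $\phi$ is a complex polynomial of degree at most $n$ with simple zeros, $v\ge1$ is an integer, and
$$|\phi|\le\tfrac14\ \text{ on }D(0,1),\qquad\|\phi(w/8)\|\ge2^{-v}.\tag{3.1}$$
In particular $|\phi''|\le2$ on $D(0,\frac12)$. Let $Z$ be the set of zeros in $D(0,\frac12)$, and put
$$n_0=\min(n,v),\qquad\lambda(\zeta)=\log^+\frac1{|\phi'(\zeta)|},\qquad B=n_0v+\sum_{\zeta\in Z}\lambda(\zeta).$$

**Lemma 3.1.** We have $|Z|=O(n_0)$. If $\phi=u\prod_{\zeta\in Z}(z-\zeta)$, then $|u|\le2^{|Z|}$ on $D(0,1)$ and $|u'/u|=O(n_0)$ on $D(0,\frac14)$.

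*Proof.* The bound on $|u|$ follows from the maximum principle. The bounds $|Z|\le n$ and $|u'/u|\le4n$ are immediate.

By (3.1) and Cauchy's estimates, $|\phi(z_0)|\ge2^{-v-1}$ for some $z_0\in D(0,\frac14)$. Put $\psi=u\prod_{\zeta\in Z}(1-\bar\zeta z)$, so that $|\psi|\le1$ on the unit disc. Each Blaschke factor $(z_0-\zeta)/(1-\bar\zeta z_0)$ has modulus at most $\frac23$, which gives $|Z|=O(v)$.

The function $-\log|\psi|$ is nonnegative and harmonic for $|z|<\frac12$, and is at most $v+1$ at $z_0$. By Harnack's inequality its gradient is $O(v)$ on $D(0,\frac14)$. Hence $|u'/u|=O(v)$ there. ∎

For a square $S$ with center $c$ and side $\sigma=2^{-s}$, write
$$\phi_S(w)=\phi(c+\sigma w)=\sum_ja_jw^j,\qquad\|S\|=\|\phi_S\|.$$
A *Weyl tree* is built as follows. Its root $S_0$ has center $0$ and side $\frac18$. Each node $S$ has an integer *label* $T(S)$ within 1 of $-100\log\|S\|$, and one of three types.

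- It may be declared **dead** if $|a_0|>\frac12\|S\|$, and must be if $|a_0|>\frac34\|S\|$. A dead square contains no zero.
- It is **final** if it is not dead, $s\ge1000v$, and $T(S)\le101s$.
- Otherwise it is **internal**, and its children are its four quarters.

The results below hold for all permitted choices. Let $S^+$ denote the parent of $S$, with the convention $T(S_0^+)=0$, and put
$$k(S)=T(S)-T(S^+).$$
By (3.1), $1\le k(S_0)=O(v)$.

**Lemma 3.2.**

(a) If $S$ is $m\ge0$ generations below $A$, then $\|\phi_S(2^{m/3}w)\|\le\|A\|$.

(b) If $S'$ is a child of $S$, then $1\le k(S')=O(k(S))$.

*Proof.* (a) We have $\phi_S(w)=\phi_A(e+2^{-m}w)$ with $|e|\le(1-2^{-m})/\sqrt2$, and $|e|+2^{-2m/3}\le1$.

(b) We have $\phi_{S'}(w)=\phi_S(e+w/2)$ with $|e|+\frac12<0.854$. Since $|a_0|\le\frac34\|S\|$, it follows that $\|S'\|\le0.964\|S\|$. This gives $k(S')\ge1$.

Next, $|\phi_S|\le\|S'\|$ for $|w|\le0.14$. By (a), $|\phi_S|\le\|S^+\|$ for $|w|\le1.25$, where we read $\|S_0^+\|=1$. Also $\|S\|\le11\max_{|w|=1.1}|\phi_S|$. Hadamard's three circles theorem gives
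$$\|S\|\le11\,\|S'\|^\theta\|S^+\|^{1-\theta}$$
for an absolute constant $\theta>0$. Taking logarithms gives $k(S')=O(k(S))$. ∎

**Lemma 3.3.** If $S$ is final, then $D(c,2^{-s/50})$ contains exactly one zero $\zeta$, and
$$|\zeta-c|\le2^{3-s},\qquad|\phi'(\zeta)|\ge2^{-s/50},\qquad\log|\phi'(\zeta)|=s-\tfrac1{100}T(S)+O(1).$$
The sum of $s$ over all final squares is $O(B)$.

*Proof.* We have $\|S\|\ge2^{-1.01s-0.01}$ and $|a_0|\le\frac34\|S\|$. Cauchy's estimates give $\sum_{j\ge2}|a_j|\le\sigma^2$. Hence $\|S\|/5\le|a_1|\le\|S\|$. Therefore $|\phi'(c)|\ge2^{-s/100-3}$ and $|\phi(c)/\phi'(c)|\le4\sigma$. As $|\phi''|\le2$ and $s\ge1000$, Lemma 1.1 applies with $r=2^{-s/50}$ and gives the first claims.

If $s>1000v$, then $T(S)>T(S^+)>101(s-1)$, because the parent is internal. In that case $s=100\lambda(\zeta)+O(1)$. Thus each $\zeta\in Z$ arises from $O(1)$ final squares, each with $s=O(v+\lambda(\zeta))$. ∎

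**Lemma 3.4.** The tree is finite, and
$$\sum_{S\ne S_0}k(S)^2=O(B\log^22n).$$
In particular, every zero in $S_0$ lies in a final square.

*Proof.* Put
$$\nu(S)=n_0\sigma+\sum_{\zeta\in Z}\min\Big(1,\frac\sigma{|c-\zeta|}\Big).$$
Note that $D(c,2\sigma)\subset D(0,\frac14)$.

*Step 1: internal squares have $\nu(S)>c_0$, for an absolute constant $c_0>0$.* If $\nu(S)$ is small, Lemma 3.1 gives $|\phi'/\phi|=O(\nu(S)/\sigma)$ on $D(c,2\sigma)$. Then $|\phi/a_0-1|\le\frac1{10}$ on that disc. So $\sum_{j\ge1}|a_j|\le|a_0|/10$, and $S$ is dead.

*Step 2: a child $S'$ of $S$ has $k(S')=O(\nu(S))$.* Let $c'$ be its center. Averaging $\log|\phi|$ over the circle $|z-c'|=\sigma/2$ gives
$$\|S'\|\ge|u(c')|\prod_{\zeta\in Z}\max(\sigma/2,|c'-\zeta|).$$
On the other hand, $\|S\|\le2\max_{D(c,2\sigma)}|\phi|$. Hence
$$\log\frac{\|S\|}{\|S'\|}\le1+O(n_0\sigma)+\sum_{\zeta\in Z}\log\frac{|c'-\zeta|+3\sigma}{\max(\sigma/2,|c'-\zeta|)}=O(1+\nu(S)).$$
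Now use Step 1. It remains to sum $\nu(S)^2$ over the internal squares.

*Step 3: only nearby zeros matter.* Call $\zeta\in Z$ *near* $S$ if $|c-\zeta|\le C_1n_0\sigma$. Choose the constant $C_1$ so that the other zeros contribute at most $c_0/4$ to $\nu(S)$. Let $\nu'(S)$ be the contribution of the near zeros. For internal $S$ we have $\nu\le2(n_0\sigma+\nu')$, and even $\nu\le2\nu'$ when $n_0\sigma\le c_0/4$.

Only $O(\log2n)$ sides $\sigma$ violate the last condition. For each of them, the terms $(n_0\sigma)^2$ sum to at most $n_0^2\le B$. So it suffices to sum $\nu'(S)^2$.

If $\zeta$ is near $S$, then
$$\|S\|\ge\sigma|\phi'(c)|\ge\sigma\big(|\phi'(\zeta)|-2C_1n_0\sigma\big).$$
Once $s$ exceeds a large constant times $v+\lambda(\zeta)$, this gives $T(S)\le101s$, so $S$ is not internal. Thus $\zeta$ is near internal squares of only $O(v+\lambda(\zeta))$ different sides. Every sufficiently small internal square has a near zero, so the tree is finite.

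*Step 4: summation over pairs of zeros.* For fixed $\sigma$ and $\zeta$, the sum of $\min(1,\sigma/|c-\zeta|)^2$ over the squares near $\zeta$ is $O(\log2n)$. Expand $\nu'(S)^2$ as a sum over pairs $(\zeta,\zeta')$. By Cauchy–Schwarz, each pair contributes $O(\log2n)$ for each side $\sigma$ at which both zeros are near a common internal square.

A pair $(\zeta,\zeta)$ has $O(v+\lambda(\zeta))$ such sides. A pair $\zeta\ne\zeta'$ has at most $O(\log2n)+\log(1/|\zeta-\zeta'|)$. Finally, by Lemma 3.1,
$$\sum_{\zeta'\ne\zeta}\log\frac1{|\zeta-\zeta'|}=\log\frac{|u(\zeta)|}{|\phi'(\zeta)|}\le|Z|+\lambda(\zeta).$$
Adding these contributions proves the bound. ∎

## 4. Building the tree

Suppose $\phi$ is accessible only through an oracle. An oracle value of *length* $\Lambda$ is a value of $\phi$ with error at most $2^{-\Lambda}$. A *round* is a set of values requested simultaneously.

**Proposition 4.1.** Given $n$, $v$ and a bound $\bar B\ge B$, we can compute the final squares of a Weyl tree, with their labels, in $\tilde O(n^\varepsilon B)$ bit operations. The algorithm uses $\tilde O(1)$ rounds of oracle values, of total length $\tilde O(B)$. Here $\tilde O$ hides powers of $\log(2n\bar B)$.

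The rest of this section is the proof. Put $q=2^{-1/100}$, so that $\|S\|$ is approximately $q^{T(S)}$.

### 4.1 Models

A *model of $A$ of accuracy $\Lambda$* is a polynomial $p$ with $\|\phi_A(7w/8)-p\|\le q^\Lambda$. It gives values of $\phi$ on $D(c_A,\frac78\sigma_A)$. This disc contains $D(c_S,\sigma_S)$ for every proper descendant $S$ of $A$.

**Lemma 4.2.** Let $A'$ be $m\ge0$ generations above $A$, and let $H\ge\max(\Lambda-T(A'),m+1)$. A model of $A$ of accuracy $\Lambda$ can be computed in time $\tilde O(KH)$ from
$$K=O\big(\min(n,H/(m+1))\big)$$
values of $\phi$ on the circle $|z-c_A|=\frac78\sigma_A$, each with error $q^{\Lambda+O(H)}$. Up to a common power of two, its $K$ coefficients are Gaussian integers of $O(H)$ bits.

*Proof.* By Lemma 3.2(a), the $j$-th coefficient of $\phi_A(7w/8)$ has modulus at most $\|A'\|2^{-(m+1)j/6}$. Interpolation at the $K$-th roots of unity reduces exponents modulo $K$. Its error in norm is therefore at most $20\|A'\|2^{-(m+1)K/6}$, and is zero if $K>n$. Take the least power of two $K$ for which this is at most $q^\Lambda/2$.

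Sample errors of $q^\Lambda/(8K)$ add at most $q^\Lambda/8$. All samples have modulus $O(q^{\Lambda-H})$, so an FFT with $O(H)$-bit numbers suffices. ∎

To *expand* an internal square $S$, compute a model of $S$ of accuracy $T(S)+Ck(S)$, where $C$ is a large constant. Here $m=0$ and $H=Ck(S)$. Substitute into it the four affine maps corresponding to the children; each has norm below 1. By Lemma 3.2(b), this gives each $\phi_{S'}$ within $10^{-3}\|S'\|$, which suffices to assign its label and type. The substitutions cost $\tilde O(KH)$.

The label and type of $S_0$ are computed at the start by the same interpolation. This uses $O(n_0)$ oracle values of length $O(v)$ on the circle $|z|=\frac18$.

### 4.2 The schedule

Regard labels as times. The *lifetime* of $S$ is the interval $I(S)=(T(S^+),T(S)]$, of length $k(S)$. The *frontier* at time $t$ is
$$\mathcal F(t)=\{S:t\in I(S)\}.$$
From now on a node counts as its own ancestor. If $S\in\mathcal F(t)$ and $1\le t'\le t$, exactly one ancestor of $S$ lies in $\mathcal F(t')$.

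Let $t_{\max}$ be the largest label; by Lemma 3.4 it is $\tilde O(B)$. Let $G$ be an integer equal to a sufficiently large constant times $\log(2n\bar B)$, rounded up. In particular $2^{G-1}>t_{\max}+1$.

For $t=1,2,\dots$, until the frontier is empty, consider all $j\ge0$ such that $\delta=G^j$ divides $t$. In decreasing order of $j$, run **batch $(t,j)$**:

1. If $t>G\delta$, select for each $S\in\mathcal F(t)$ an ancestor, called its *anchor*, as described below. For each distinct anchor, build one model of accuracy $t+G\delta$.
2. Expand every unexpanded internal $S\in\mathcal F(t)$ with $\delta\le k(S)<G\delta$.

A lifetime of length at least $\delta$ contains a multiple of $\delta$. Hence every internal square is expanded before its children enter the frontier.

*Selecting the anchor.* For $0\le i\le G$, let $A_i$ be the ancestor of $S$ in $\mathcal F(t-i\delta)$. For $i<G$, let $m_i$ be the number of generations from $A_{i+1}$ down to $A_i$. Labels increase strictly, so $0\le m_i\le\delta$. The numbers $m_i+1$ cannot halve $G-1$ times in a row. So there is an $i$ with
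$$1\le i\le G-1,\qquad m_i+1\ge\tfrac12(m_{i-1}+1).$$
The anchor is $A_i$. Lemma 4.2, with $A'=A_{i+1}$ and $H=2G\delta$, shows that its model needs
$$K=O\Big(\min\Big(n,\frac{G\delta}{m_{i-1}+1}\Big)\Big)\tag{4.1}$$
samples. If several squares select the same anchor, use the data of any one of them.

### 4.3 Supplying the samples

In either step of batch $(t,j)$, sample errors of $q^{t+C_2G\delta}$ suffice, for an absolute constant $C_2$. Let $t'$ be the largest multiple of $G\delta$ not exceeding $t$.

*Case $t'\le G^2\delta$.* Ask the oracle. This happens for at most $G^2+G$ batches for each $j$. Each sample has length $O(G^2\delta)$.

*Case $t'>G^2\delta$.* Batch $(t',j+1)$ has already built anchor models. Given $S\in\mathcal F(t)$, let $A^*$ be the anchor that this earlier batch selected for the ancestor of $S$ in $\mathcal F(t')$. It lies on the frontier at a time between $t'-G^2\delta$ and $t'-G\delta\le t-G\delta$.

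Thus $A^*$ is an ancestor both of $S$ and of the new anchor of $S$, at most $2G^2\delta$ generations above them. The disc of its model contains all the required sample points. The accuracy of that model is
$$t'+G^2\delta\ge t+(G-1)G\delta,$$
which suffices because $G$ is large.

Evaluate each such model at all points requested from it in the batch, by Proposition 2.1 applied to its real and imaginary parts. For a model with $K^*$ coefficients and $N$ requested points, the cost is $\tilde O(n^\varepsilon(K^*+N)\delta)$. Each model is used in at most $G$ batches.

### 4.4 Total cost

Give a model built from $K$ samples in batch $(t,j)$ the *weight* $K\delta$, and let $\Omega$ be the total weight. By §4.3, the arithmetic costs $\tilde O(n^\varepsilon\Omega)$. The oracle is used in $\tilde O(1)$ rounds, with total length $\tilde O(\Omega)$. We show that $\Omega=\tilde O(B)$.

*Expansions.* Expanding $S\ne S_0$ has weight $O(k(S)^2)$, and expanding $S_0$ has weight $O(n_0v)$. Apply Lemma 3.4.

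*Anchors equal to $S_0$.* In this case $\delta\le t-i\delta\le T(S_0)=O(v)$. For each $j$ there are $O(Gv/\delta)$ such models, each of weight $O(Gn_0\delta)$. Their total weight is $\tilde O(n_0v)$.

*Other anchors.* Fix $j$, and consider an anchor $A_i\ne S_0$ of batch $(t,j)$. The path from $A_i$ to $A_{i-1}$ has $m_{i-1}+1$ nodes $U$. Their lifetimes cover the window $J=(t-i\delta,\,t-(i-1)\delta]$. By Cauchy–Schwarz,
$$\frac{\delta^2}{m_{i-1}+1}\le\sum_U|I(U)\cap J|^2\le\sum_Uk(U)\,|I(U)\cap J|.$$
By (4.1), the weight of the model is covered by charging $O(G)\,k(U)|I(U)\cap J|$ to each pair $(U,J)$.

The pair $(U,J)$ determines the anchor: it is the ancestor of $U$ on the frontier at the left endpoint of $J$. The pair also leaves fewer than $G$ possibilities for $t$. Hence it is charged fewer than $G$ times. The windows $J$ partition the time axis, so the total charge for this $j$ is
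$$O(G^2)\sum_{U\ne S_0}k(U)^2=\tilde O(B).$$
There are $\tilde O(1)$ values of $j$, so $\Omega=\tilde O(B)$.

*Bookkeeping.* A node stores its depth, label, type and quadrant, and pointers to its $2^a$-th ancestors. It does not store its center. Maintaining frontiers and finding anchors costs $\tilde O(1)$ per frontier element, and
$$\sum_t|\mathcal F(t)|=\sum_Sk(S)=\tilde O(B).$$
The position of a modelled square relative to $A^*$, or to $S_0$ in the oracle case, is read along $O(G^2\delta)$ edges. This cost is covered by its weight. Writing out the centers of the final squares costs $\tilde O(B)$ by Lemma 3.3. This proves Proposition 4.1. ∎

## 5. Proof of Theorem A

We first prove an oracle version, which is also used in §6. Write $\tilde p(x)=x^np(1/x)$.

**Proposition 5.1.** Let $p\in\mathbb C[x]$ be square-free of degree $n\ge2$, with $|\mathrm{lc}\,p|\ge1$ and $\|p\|\le2^\tau$, where $\tau\ge\log2n$ is an integer. Assume that $|p(0)|\ge1$ or $\tau\ge n$. Put
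$$\mathcal B=n\tau+\log^+\frac1{|\mathrm{Res}(p,p')|}.$$
Assume that an upper bound for $\mathcal B$ is given, and let $\tilde O$ hide powers of its logarithm.

Using $\tilde O(n^\varepsilon\mathcal B)$ bit operations, and $\tilde O(1)$ rounds of queries to $p$ and $\tilde p$ of total price $\tilde O(\mathcal B)$, we can compute for each root $\zeta$ exactly one *record* $(y,\ell)$, with $y$ dyadic and $\ell\ge\tau$, such that
$$|y-\zeta|\le2^{-10\ell},\qquad|p'(\zeta)|\ge2^{-\ell},\qquad|\zeta-\zeta'|\ge2^{-\ell}\ \text{ for all other roots }\zeta'.\tag{5.1}$$
Moreover $\sum\ell=\tilde O(\mathcal B)$, and we obtain each $\log|p'(\zeta)|$ up to an additive $O(1)$.

*Proof.* We find the roots in the unit disc of each $g\in\{p,\tilde p\}$.

**Step 1: amortization.** The numbers
$$\log\frac{n2^\tau\max(1,|\zeta|)^{n-1}}{|p'(\zeta)|}$$
are nonnegative. Their sum is $n\log(n2^\tau)+(n-1)\log M(p)-\log|\mathrm{Res}(p,p')|\le3\mathcal B$. Since $\tilde p'(1/\zeta)=-\zeta^{2-n}p'(\zeta)$, both choices of $g$ satisfy
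$$\sum_{g(\eta)=0}\log^+\frac1{|g'(\eta)|}\le3\mathcal B.\tag{5.2}$$

**Step 2: an adaptive covering.** Consider the dyadic squares $Q\subset[-1,1]^2$, with center $c$ and side $\sigma\le1$, that meet $D(0,1)$. For $L\ge\tau$, let $\mathcal W_L$ consist of the maximal such squares for which
$$D(c,8\sigma)\subset D(0,1)\quad\text{or}\quad\sigma\le L/n.$$
They cover the unit disc, and each lies in a square of $\mathcal W_{2L}$. On $D(c,8\sigma)$ we have $|z|\le1+9L/n$. Hence $|z|^n\le2^{13L}$ and $|g|\le2^{14L}$ there.

Maximality gives $\sigma>\frac12\min(1,L/n)$ and $|c|>1-17\sigma$. So $\mathcal W_L$ has $O(1/\sigma)$ squares of side $\sigma$, and $O(1+n/L)$ squares in all.

To *test* $Q$ at level $L$, estimate $\|g(c+\sigma w)\|$ within $2^{-L-2}$. As in Lemma 4.2, this needs $O(\min(n,L))$ queries of price $O(L)$. The estimate certifies one of the following.

- The norm is at least $2^{-L-1}$. We *accept* $Q$.
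- The norm is at most $2^{-L}$. We call $Q$ *deep*.

Test all of $\mathcal W_\tau$ at level $\tau$. At level $2L$, test the squares of $\mathcal W_{2L}$ that contain a deep square of level $L$. We claim that there are $O(\log2n)$ levels, and that at each level
$$(\text{number of squares tested})\cdot L\min(n,L)=O(n\tau).\tag{5.3}$$
This is clear for $L=\tau$.

Suppose $|g(0)|\ge1$. On each circle $|z|=\rho\le1$, the function $\log|g|$ has mean at least $0$ and maximum at most $\tau$. So $|g|\le2^{-L}$ on at most a fraction $\tau/L$ of the circle.

For a deep square, $|g|\le2^{-L}$ on $D(c,\sigma)\cap D(0,1)$. This set has area at least a constant times $\sigma^2$ and lies in $\{|z|>1-18\sigma\}$. For fixed $\sigma$ these sets overlap boundedly. Thus there are $O(\tau/(\sigma L))$ deep squares of side $\sigma$, and $O((\tau/L)\max(1,n/L))$ in all. This proves (5.3) at the next level. It also shows that no square is deep once $L$ exceeds a constant times $n+\tau$.

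Suppose instead that $\tau\ge n$. Then $\mathcal W_L$ consists of four unit squares. Each disc $D(c,1)$ contains $D(0,\frac14)$, where $\max|g|\ge4^{-n}$. No square is deep for $L>2n$, and the claim follows again.

**Step 3: the local problems.** The accepted squares cover the unit disc. If $Q$ is accepted at level $L$, then
$$\phi(z)=2^{-16L}g(c+8\sigma z)$$
satisfies (3.1) with $v=18L$, and $S_0$ corresponds to $Q$. An oracle value of length $\Lambda\le2L$ can be answered by $0$. A longer one is a query to $g$ of price $O(\Lambda)$.

Since $\sigma\ge1/(2n)$, the parameter $B$ of this local problem is at most
$$O(L\min(n,L))+\sum_{g(\eta)=0,\ \eta\in D(c,4\sigma)}\log^+\frac1{|g'(\eta)|}.$$
Each root lies in $O(1)$ of these discs for each level and side. By (5.2) and (5.3), the parameters $B$ sum to $\tilde O(\mathcal B)$. Run Proposition 4.1 on all accepted squares simultaneously, merging their rounds.

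**Step 4: records.** A final square has $s\ge18000L$. By Lemma 3.3 it gives a point $x$ within $2^{6-s}$ of a root $\eta$ of $g$. Moreover $|g'(\eta)|\ge2^{-s/50}$, and all other roots of $g$ are at distance at least $2^{-s/45}$ from $\eta$.

If $g=p$, put $\zeta=\eta$ and $y=x$. If $g=\tilde p$, put $\zeta=1/\eta$ and let $y$ be $1/x$ rounded within $2^{-s}$. In this case $2^{-\tau}\le|\eta|\le2$ and $|\eta|^n\le2^{13L}$. Hence
$$|y-\zeta|\le2^{2\tau+8-s},\qquad|p'(\zeta)|\ge2^{-13L-s/50},\qquad|\zeta-\zeta'|\ge2^{-s/45-3}.$$
In both cases (5.1) holds for the power of two $\ell\in[s/40,s/20)$. Lemma 3.3 also gives $\log|p'(\zeta)|$ up to $O(1)$, and the bound on $\sum\ell$. Every root gets a record.

Finally, two records with $\ell\le\ell'$ are within $2^{1-10\ell}$ of each other if they describe the same root, and at least $2^{-\ell-1}$ apart otherwise. For each of the $\tilde O(1)$ values of $\ell$, round the records with parameter at least $\ell$ to a grid of mesh $2^{-10\ell}$. Sorting and searching nearby grid points removes duplicates in time $\tilde O(\sum\ell)$. ∎

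**Proof of Theorem A.** Increase $\tau$ by $O(\log n)$ so that $\tau\ge\log2n$ and all norms involved are at most $2^\tau$. If $f(0)=0$, report that root and divide by $x$. The other roots have modulus at least $2^{-\tau}$, so this changes only constants below. Degree at most one is trivial.

Now $|f(0)|\ge1$ and $|\mathrm{Res}(f,f')|\ge1$, so Proposition 5.1 applies with $\mathcal B=n\tau$. Answer each round by Proposition 2.1. By (5.1), the discs $D(y,2^{-10\ell})$ are disjoint, and a root is real exactly when its disc meets the real axis. This proves part 1.

For part 2, apply Newton's iteration to all roots simultaneously. One step replaces the error $e=y-\zeta$ by
$$\frac{e^2\Sigma}{1+e\Sigma},\qquad\text{where }\Sigma=\sum_{\zeta'\ne\zeta}\frac1{y-\zeta'},\quad|\Sigma|\le2^{2\ell}.$$
Thus an error bound $2^{-b}$ with $b\ge10\ell$ improves to $2^{-3b/2}$, with room for rounding. Since $|f'(y)|\ge2^{-O(\ell)}$, the step needs queries to $f$ and $f'$ of price $O(b+n\log^+|\zeta|)$.

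To obtain $g(\zeta)/f'(\zeta)$, it suffices to know $\zeta$, $g(\zeta)$ and $f'(\zeta)$ to $O(L_\zeta+\ell+n\log^+|\zeta|)$ bits. There are logarithmically many rounds, and $\sum_\zeta\log^+|\zeta|\le\tau$. Proposition 2.1 gives the stated cost. ∎

## 6. Bivariate systems and curve topology

### 6.1 Proof of Theorem C

Mehrabi and Schost [MS] compute a rational univariate representation of the solution set by a Monte Carlo algorithm, in $\tilde O(d^{4+\varepsilon}+d^{3+\varepsilon}\tau)$ bit operations. After clearing denominators, it consists of an integer $t$ of $O(\log d)$ bits and polynomials $f,g\in\mathbb Z[U]$ of degree at most $d^2$ and bit size $\tilde O(d^2+d\tau)$, with $f$ square-free. The solutions are
$$(u-ty,\ y),\qquad f(u)=0,\quad y=g(u)/f'(u).$$
Use Theorem A to compute each $u$ and $y$ within $2^{-10\ell}/(1+|t|)$, where $\ell$ comes from the record of $u$. The resulting boxes have disjoint images under $X+tY$, so they are disjoint. The cost is as claimed, after rescaling $\varepsilon$. ∎

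### 6.2 Theorem B: the symbolic step

Assume $d\ge2$. We use the following standard fact [BPR, §11.6; KeS]. For all but $d^{O(1)}$ integers $s$, the polynomial $P(X+sY,Y)$ is in *generic position*: its $Y^d$-coefficient $a$ is a nonzero constant, and every fiber has at most one multiple root.

Apply a random shear with $s\le d^{O(1)}$, checking that $a\ne0$. It gives generic position with probability at least $0.9$ and preserves the isotopy type. Increase $\tau$ by $O(d\log d)$ so that $\|P\|\le2^\tau$ and $\tau\ge d$. The targets are now $\tilde O(d^{3+\varepsilon}\tau)$ and $\tilde O(d^4\tau)$.

Let $R=\mathrm{Res}_Y(P,P_Y)$, and let $R^*$ be its primitive square-free part. The polynomial $R$ and its divisors have degree at most $d^2$ and bit size $O(d\tau)$. For a root $\alpha$ of $R$, let $\mu_\alpha$ be its multiplicity, and put
$$k_\alpha=\deg\gcd(P(\alpha,Y),P_Y(\alpha,Y)).$$
Write $R^*=\prod_kR_k$, where $R_k$ collects the roots with $k_\alpha=k$.

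Let $\mathrm{sr}_k\in\mathbb Z[X]$ be the principal subresultant coefficients of $P$ and $P_Y$. Then $k_\alpha$ is the least $k$ with $\mathrm{sr}_k(\alpha)\ne0$ [BPR]. Hence
$$U_1=R^*,\qquad U_{k+1}=\gcd(U_k,\mathrm{sr}_k),\qquad R_k=U_k/U_{k+1}.\tag{6.1}$$

*Las Vegas computation of the $R_k$.* All $\mathrm{sr}_k$ can be computed in $\tilde O(d^4\tau)$ by modular evaluation and the fast Euclidean algorithm. A gcd with cofactors, in degree $N$ and bit size $\Lambda$, costs expected $\tilde O(N^2+N\Lambda)$ [GG, Chapters 6 and 11]. So $R^*$ and (6.1) cost expected $\tilde O(d^4\tau)$.

*Monte Carlo computation of the $R_k$.* Villard [Vi, Corollary 6.1] computes the last invariant factor of the Sylvester matrix of two coprime polynomials of degree at most $d$ in $\mathbb F_p[X,Y]$. His Monte Carlo algorithm takes $d^{2+\varepsilon}(\log p)^{1+o(1)}$ bit operations, and repetition reduces its error probability. This invariant factor has the same roots as the resultant.

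Choose $O(d\tau)$ distinct random primes between $d^2$ and $(d\tau)^C$, for a large constant $C$. With probability at least $0.9$, none divides the nonzero integer
$$a\cdot\mathrm{lc}(R)\cdot\mathrm{Res}(R^*,R^{*\prime})\cdot\prod_k\mathrm{Res}(R_k,\mathrm{sr}_k),$$
which has $(d\tau)^{O(1)}$ bits. (Resultants involving a constant $R^*$ or $R_k$ are omitted.) For these primes, the square-free part of the invariant factor is $R^*/\mathrm{lc}(R^*)$ modulo $p$. Chinese remaindering and rational reconstruction give $R^*$ in total time $\tilde O(d^{3+\varepsilon}\tau)$.

For one of the primes, compute all $\mathrm{sr}_k\bmod p$ and run (6.1) modulo $p$, in time $\tilde O(d^4)$. By the choice of $p$, this gives the pairwise coprime reductions of the $R_k$. Multifactor Hensel lifting [GG, §15.5] recovers the $R_k$ in time $\tilde O(d^3\tau)$.

*Locating the critical values.* In either case, compute $A=\sum_kkR_k'R^*/R_k$ by a balanced tree, in time $\tilde O(d^3\tau)$. Then $k_\alpha=A(\alpha)/R^{*\prime}(\alpha)$. Theorem A isolates the real roots $\alpha$ and gives every $k_\alpha$. Its proof also gives $\log|R^{*\prime}(\alpha)|$ up to $O(1)$. The rest of the algorithm is deterministic.

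### 6.3 A weighted bound

Fix integers $b_\alpha=\Theta(d\tau+d^2\log^+|\alpha|)$, with a sufficiently large constant. Since $\log M(R)=O(d\tau)$, we have $\sum_\alpha\mu_\alpha b_\alpha=O(d^3\tau)$.

The roots $y$ of $P(x,Y)$ satisfy $|y|\le2^\tau\max(1,|x|)$. We may therefore assume that $2^{b_\alpha}$ bounds

- $|R^{*\prime\prime}|$ on $D(\alpha,1)$, and
- the first and second partial derivatives of $P$ for $|x-\alpha|\le1$ and $|y|\le2^{\tau+1}(1+|\alpha|)$.

This region contains all points used below.

Put $R^{[\mu]}=R^{(\mu)}/\mu!$, and consider the nonzero numbers
$$a^d,\qquad R^{*\prime}(\alpha),\qquad R^{[\mu_\alpha]}(\alpha),\qquad P_Y(\alpha,\gamma)\ \text{ for each simple root }\gamma\text{ of }P(\alpha,Y).\tag{6.2}$$
Let $e_\alpha$ be the sum of $\log^+(1/|\xi|)$ over the numbers $\xi$ in this list. The next lemma is a variant of the amortized bounds of [DDRRS].

**Lemma 6.1.** $\sum_\alpha\mu_\alpha e_\alpha=O(d^3\tau)$.

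*Proof.* Let $\theta_\alpha$ be the product of the list (6.2). The number $\Theta=\prod_\alpha\theta_\alpha^{\mu_\alpha}$ is Galois invariant, hence rational.

Fix a $p$-adic absolute value on $\overline{\mathbb Q}$ and put $m_\alpha=\max(1,|\alpha|_p)$. Gauss's lemma for $P(\alpha,Y)$ gives $|a|_p\prod_\gamma\max(1,|\gamma|_p)\le m_\alpha^d$. Also $|P_Y(\alpha,\gamma)|_p\le m_\alpha^d\max(1,|\gamma|_p)^d$. Therefore $|\theta_\alpha|_p\le m_\alpha^{4d^2}$.

Gauss's lemma for $R$ gives $|\mathrm{lc}\,R|_p\prod_\alpha m_\alpha^{\mu_\alpha}\le1$. So $\mathrm{lc}(R)^{4d^2}\Theta$ is a nonzero integer, and $\log|\Theta|\ge-O(d^3\tau)$.

On the other hand, $\sum_\gamma\log^+|\gamma|\le\tau+d\log^+|\alpha|$. Hence the sum of $\log^+|\xi|$ over (6.2) is $O(b_\alpha)$. Multiplying by $\mu_\alpha$, summing, and subtracting $\log|\Theta|$ proves the lemma. ∎

### 6.4 Connecting the branches

We read the structure of a critical fiber from two nearby square-free fibers. Fix a real root $\alpha$ of $R$, and drop the subscript $\alpha$ from $b,e,k,\mu$. Start with an integer
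$$E\ge20b+\log^+(1/|R^{*\prime}(\alpha)|)$$
within $O(1)$ of this bound. By Taylor's formula, every other root of $R$ is at distance at least $2^{2-E}$ from $\alpha$. Repeat the following steps, doubling $E$ each time.

1. Compute dyadic numbers $x^\pm$ with $2^{-E-1}\le\pm(x^\pm-\alpha)\le2^{-E}$.
2. Apply Proposition 5.1 to both polynomials $P(x^\pm,Y)$.
3. *Mark* complex roots $y$ so that every marked root has $|P_Y(x^\pm,y)|\ge2^{-E/8}$, and every root with $|P_Y(x^\pm,y)|\ge2^{-E/9}$ is marked.
4. Stop if both fibers have $d-k-1$ marked roots.

**Lemma 6.2.** In generic position the loop stops with $E=O(b+e)$. Whenever it stops, its data determine the ordered real points above $\alpha$ and their connections to the real points above $x^\pm$.

*Proof.* Let $(x_0,y_0)$ be a point of the complex curve with $|x_0-\alpha|\le2^{-E}$ and $|P_Y(x_0,y_0)|\ge2^{-E/8}$. For $|x-\alpha|\le2^{-E}$ and $|y-y_0|\le2^{-E/4}$, we have
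$$|P(x,y_0)|\le2^{b+1-E},\qquad|P_Y(x,y)-P_Y(x_0,y_0)|\le2^{b+1-E/4}\le\tfrac18|P_Y(x_0,y_0)|.$$
By Lemma 1.1, $P(x,Y)$ has exactly one root in $D(y_0,2^{-E/4})$. That root is simple and lies within $2^{-E/2}$ of $y_0$.

Apply this with $(x_0,y_0)=(\alpha,\gamma)$ for each simple root $\gamma$. Once $E\ge9(e+1)$, each simple root yields a marked root in both neighboring fibers. Conversely, the branch through a marked root ends at a simple root above $\alpha$, and distinct marked roots of one fiber end at distinct simple roots. In generic position there are $d-k-1$ simple roots. This proves the first claim.

Now suppose the loop stops. The fiber above $\alpha$ has $d-k$ distinct roots, at least one of them multiple. So it has exactly one multiple root $\beta$, which is real and has multiplicity $k+1$. All unmarked branches end at $\beta$. By the implicit function theorem, the real marked roots on each side correspond, in order, to the real simple roots.

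It remains to locate $\beta$ among the real simple roots. This is needed when $(\alpha,\beta)$ is an isolated point. Assume that a simple root exists, and let $\gamma_0$ be one nearest to $\beta$, at distance $\rho$. The first paragraph gives $\rho\ge2^{-E/4-1}$ and $|P_Y(\alpha,\gamma_0)|\ge2^{-E/8-1}$.

If $|w-\beta|=\rho/4$, then $|w-\gamma_0|\ge\frac34\rho$, and $|w-\gamma|\ge\frac38|\gamma_0-\gamma|$ for every other simple root $\gamma$. Comparing linear factors gives
$$|P(\alpha,w)|\ge4^{-d}\rho\,|P_Y(\alpha,\gamma_0)|>2^{b-E}.$$
But $|P(\alpha,y(x))|\le2^{b-E}$ along every branch $y(x)$ between $\alpha$ and $x^\pm$. So the unmarked branches stay within $\rho/4$ of $\beta$.

Take any unmarked root $y^*$ above $x^-$. Let $y$ be a real marked root there, with limit $\gamma$. Then $|y-\gamma|\le\rho/8$, so
$$y-y^*=(\gamma-\beta)(1+\xi),\qquad|\xi|\le\tfrac38.$$
By (5.1), the records give $y-y^*$ with relative error below $\frac1{10}$. The sign of the real part of the computed difference is therefore the sign of $\gamma-\beta$. ∎

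### 6.5 Completion of the proof of Theorem B

Each $x^\pm$ is at least half as far as $\alpha$ is from every other root of $R$. Hence
$$|R(x^\pm)|\ge2^{-\mu(E+1)-d^2}\,|R^{[\mu]}(\alpha)|.$$
Proposition 5.1 applies to $P(x^\pm,Y)$ with degree $d$ and size parameter $\lceil\tau+d\log^+|x^\pm|\rceil\ge d$. The resultant of this polynomial and its derivative is $R(x^\pm)$. So its parameter $\mathcal B$ is $O(\mu E+e)$.

Run the loops for all real $\alpha$ simultaneously. In generic position, Lemmas 6.1 and 6.2 show that there are $O(\log(d\tau))$ iterations. In each, the precisions $E$ and the parameters $\mathcal B$ sum to $O(d^3\tau)$.

Theorem A(2) supplies the points $x^\pm$. Merge the oracle rounds of all fibers, and answer them by Proposition 2.1 for the two fixed polynomials $P(X,Y)$ and $Y^dP(X,1/Y)$. After rescaling $\varepsilon$, the total cost is $\tilde O(d^{3+\varepsilon}\tau)$.

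Between consecutive real roots of $R$, the curve is a disjoint union of graphs of continuous functions. There are no vertical asymptotes, because $a$ is constant. So we connect the real points of neighboring regular fibers in order, and use Lemma 6.2 at the critical fibers. The outermost branches are unbounded. If $R$ has no real root, it suffices to count the real roots of $P(0,Y)$.

Placing the $j$-th real point of the $i$-th fiber at $(i,j)$ gives the usual isotopic straight-line graph [BPR, §11.6]. It has $O(d^3)$ vertices.

The Monte Carlo algorithm stops when it exceeds its time bound, and succeeds with probability at least $2/3$. In the Las Vegas algorithm the $R_k$ are exact, so by Lemma 6.2 any completed output is correct. If the numerical part exceeds its time bound, we restart with a new shear. The expected number of attempts is bounded, and the expected cost is $\tilde O(d^4\tau)$. Returning to the original value of $\tau$ gives both bounds of Theorem B. ∎
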